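\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ha}{\widehat{\mathfrak{a}}}
\newcommand{\ba}{\overline{\mathfrak{a}}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\FN}{\mathfrak{N}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\HO}{H}
\DeclareMathOperator{\ad}{ad}
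\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}

\title[Nilpotent CoHAs and centres of quiver Hecke algebras]{Generators and relations for nilpotent cohomological Hall algebras, and the centres of cyclotomic quiver Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We present by generators and relations the cohomological Hall algebra of the nilpotent stack of any quiver without loops, in all degrees and without localisation. Non-equivariantly, it is the enveloping algebra of an explicit Lie algebra, whose graded character is given by the Kac polynomials. This Lie algebra makes sense for every symmetrisable Cartan datum, and we show that its enveloping algebra is the cocentre of the quiver Hecke algebra.

As a result, we prove the centre conjecture for cyclotomic quiver Hecke algebras in characteristic zero, in all symmetrisable types and for all parameters. In the case of a quiver, the centre is the cohomology ring of a Nakajima quiver variety.
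\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Quivers, Lie algebras and Hall algebras}
A quiver without loops determines a Kac--Moody algebra, and the positive half $U(\mathfrak n^+)$ of its enveloping algebra can be built from the geometry of the quiver in several ways. Hennecart \cite{Hen} compared these constructions. He proved that the top-dimensional part of the cohomological Hall algebra (CoHA) of the nilpotent stack is $U(\mathfrak n^+)$, so that it is presented by the Serre relations. He also proved that the characteristic cycle identifies it with the Grothendieck group of Lusztig's perverse sheaves.

Each side of this identification is the degree zero part of a much larger algebra. On one side is the whole CoHA, whose size is governed by all the coefficients of the Kac polynomials, and not only by their constant terms \cite{SV}. On the other side is the cocentre of the quiver Hecke algebra, which is the Ext-algebra of Lusztig's sheaves \cite{VV}. We find the defining relations of both algebras and show that they agree. We then use them to determine the centres of the cyclotomic quiver Hecke algebras.

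\subsection{The current Lie algebra}\label{ss:datum}
Let $\kk$ be a field of characteristic zero and $I$ a finite set, whose elements we call colours. A \emph{datum} consists of the following.
\begin{enumerate}
\item A symmetric bilinear form on $\Z^I=\bigoplus_i\Z\alpha_i$ such that $(\alpha_i,\alpha_i)\in2\Z_{>0}$ and, for $i\ne j$, $m_{ij}\coloneqq-2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)\in\N$. A variable of colour $i$ is given the degree $(\alpha_i,\alpha_i)$.
\item For $i\neq j$, polynomials $P_{ij}(x,y)=P_{ji}(y,x)$ over $\kk$, where $x$ and $y$ have colours $i$ and $j$. They are homogeneous of degree $-2(\alpha_i,\alpha_j)$, and the coefficient of $x^{m_{ij}}$ is nonzero.
\end{enumerate}
These are the usual parameters of a quiver Hecke algebra. Let $Q$ be a quiver without loops, with vertex set $I$ and $q_{ij}$ arrows from $i$ to $j$. The \emph{datum of $Q$} is given by $\kk=\Q$, the symmetrised Euler form, and $P_{ij}=(-1)^{q_{ij}}(y-x)^{q_{ij}+q_{ji}}$.

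We denote the divided differences of a polynomial $P$ by
\[
P\{x_1,\dots,x_a\}=\sum_{s=1}^a\frac{P(x_s)}{\prod_{r\ne s}(x_s-x_r)}.
\]
For $P_{ij}(x,y)$ they are taken in $x$, with $y$ as a parameter. Given symbols $e_{i,k}$ and a word $\ii=(i_1,\dots,i_n)$, the expression $e_\ii[p]=e_{i_1}\cdots e_{i_n}[p]$ is linear in the polynomial $p$ and equals $e_{i_1,k_1}\cdots e_{i_n,k_n}$ for $p=x_1^{k_1}\cdots x_n^{k_n}$. We use the same notation for brackets. When only one letter has colour $j$, its variable is called $y$.

The \emph{current Lie algebra} $\fa$ of a datum has generators $e_{i,k}$, for $i\in I$ and $k\geq0$, and relations
\begin{align}
[e_{i,k},e_{i,l}]&=0,\label{eq:R1}\\
\ad(e_i)^a(e_j)\bigl[g\cdot P_{ij}\{x_1,\dots,x_a\}\bigr]&=0\qquad(i\ne j,\ 1\le a\le m_{ij}+1),\label{eq:R2}
\end{align}
where $g$ runs over all polynomials in $x_1,\dots,x_a,y$. The generator $e_{i,k}$ has \emph{weight} $\alpha_i$ and \emph{degree} $k(\alpha_i,\alpha_i)$. For $a=1$, \eqref{eq:R2} is the usual quadratic relation between currents, and for $a=m_{ij}+1$ it is the Serre relation. The degree zero part of $\fa$ is $\mathfrak n^+$.

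\subsection{The main results}

\subsubsection{The CoHA of a quiver}
Let $Q$ be a quiver without loops and $\FN_\dd$ the stack of nilpotent representations of dimension $\dd$ of its preprojective algebra. Let $T$ be the torus which rescales the arrows of the double quiver and acts on the preprojective relation by a character. Its equivariant cohomology ring is
\[
\mathbf k=\Q[\hbar,t_h]/(t_h+t_{h^*}-\hbar),
\]
where $h$ runs over the arrows of the double quiver and $h^*$ is opposite to $h$. We consider
\[
\CH=\bigoplus_\dd\HO^\BM_*(\FN_\dd,\Q),\qquad\CH^T=\bigoplus_\dd\HO^{\BM,T}_*(\FN_\dd,\Q).
\]
They carry the CoHA product, twisted by $(-1)^{\langle-,-\rangle}$ as in \cite{Hen}, where $\langle-,-\rangle$ is the Euler form. Let $e_{i,k}$ be the $k$-th power of the tautological class on $\FN_{\alpha_i}=\mathrm B\mathbb G_{\mathrm m}$. For $i\neq j$, put
\[
\zeta_{ij}(x,y)=(-1)^{q_{ij}}\prod_{h\colon i\to j}(y-x+t_h),
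\]
where the product is over arrows of the double quiver.

\begin{theorem}\label{thm:coha}
The $\mathbf k$-algebra $\CH^T$ is generated by the $e_{i,k}$, with the defining relations
\begin{gather}
e_ie_i\bigl[g\cdot(x_1-x_2-\hbar)\bigr]=0,\label{eq:Y1}\\
\sum_{p=0}^a(-1)^p\binom ap\,e_i^pe_je_i^{a-p}\bigl[g\cdot\zeta_{ij}\{x_1+\hbar,\dots,x_p+\hbar,x_{p+1},\dots,x_a\}\bigr]=0.\label{eq:Y2}
\end{gather}
Here $i\ne j$, $1\le a\le m_{ij}+1$, and $g$ is any polynomial symmetric in the variables $x_s$. Moreover $\CH\cong U(\fa)$, where $\fa$ is the current Lie algebra of the datum of $Q$.
\end{theorem}

\subsubsection{Kac polynomials}
Let $A_\dd(q)$ be the polynomial counting the absolutely indecomposable representations of $Q$ of dimension $\dd$ over $\mathbb F_q$. Its constant term is a root multiplicity. The next theorem describes every coefficient in a similar way.

\begin{theorem}\label{thm:kac}
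For the datum of $Q$, let $\fa_{\dd,2k}$ be the component of $\fa$ of weight $\dd\neq0$ and degree $2k$. Then
\[
\sum_{k\geq0}\dim\fa_{\dd,2k}\,q^k=\frac{A_\dd(q)}{1-q}.
\]
\end{theorem}

\subsubsection{Quiver Hecke algebras}
A datum defines quiver Hecke algebras $R_\dd$, for $\dd\in\N^I$ \cite{KL,Rou}. A dominant weight $\ww\in\N^I$ defines cyclotomic quotients $R^\ww_\dd$. We write $Z(R)$ for the centre of an algebra $R$, and $\Tr(R)=R/[R,R]$ for its cocentre. Concatenation makes $\bigoplus_\dd\Tr(R_\dd)$ an algebra.

\begin{theorem}\label{thm:centre}
Consider any datum over a field of characteristic zero.
\begin{enumerate}
\item There is an algebra isomorphism $U(\fa)\to\bigoplus_\dd\Tr(R_\dd)$ sending $e_{i,k}$ to the class of $x^k\in R_{\alpha_i}=\kk[x]$.
\item For all $\dd$ and $\ww$, the map $Z(R_\dd)\to Z(R^\ww_\dd)$ is surjective.
\item For the datum of a quiver, $Z(R_\dd^\ww)$ is isomorphic, as a graded ring, to the rational cohomology of the Nakajima quiver variety $\CM(\dd,\ww)$.
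\end{enumerate}
\end{theorem}

Part (2) is known as the \emph{centre conjecture}. It says that every central element of $R^\ww_\dd$ is a symmetric polynomial. In particular, a nonzero algebra $R_\dd^\ww$ is a single block. Part (1) and Theorem \ref{thm:coha} give an isomorphism $\bigoplus_\dd\Tr(R_\dd)\cong\CH$. This extends the identification of \cite{Hen} to all degrees, for quivers without loops and with rational coefficients.

\subsection{Earlier work}
Recent extensions of \cite{Hen} concern the top degree, either for quiver varieties \cite{FL} or in symmetrisable type \cite{HJV,Fei}. For the whole CoHA, Yang and Zhao \cite{YZ} showed that the Yangian relations hold. Schiffmann and Vasserot \cite{SV} proved the purity, torsion-freeness and generation results that we use. Complete presentations were obtained in finite and affine type \cite{DPSSV}. For arbitrary quivers, one was obtained in $K$-theory after localisation at generic parameters \cite{NSS}, using wheel conditions \cite{Neg}. Quadratic and cubic relations suffice in that setting, but such a presentation cannot be specialised to $\CH$. We know of no earlier presentation of $\CH$ or $\CH^T$ for general wild quivers.

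In type ADE, Theorem \ref{thm:centre} is due to Shan--Varagnolo--Vasserot \cite{SVV}, Beliakova--Habiro--Lauda--Webster \cite{BHLW} and Webster \cite{Web}. Other known cases of the centre conjecture include degenerate cyclotomic Hecke algebras \cite{Bru} and multiplicity-free $\dd$ \cite{HL}. Hu and Shi \cite{HS} found spanning sets for the cyclotomic cocentres in general.

Our proofs use neither Kac's positivity and constant term conjectures \cite{HLRV,Hau} nor Kirwan surjectivity for quiver varieties \cite{MN}. These known theorems follow again from Theorems \ref{thm:kac} and \ref{thm:centre}.

\subsection{Strategy}
We embed the duals of certain induced modules in spaces of rational functions, and filter these by specialising variables. This method is due to Feigin and Stoyanovsky \cite{FS}; see also \cite{AK}. Dotsenko and Mozgovoy \cite{DM} used a related vertex-algebraic construction, with quadratic relations only, for Donaldson--Thomas invariants of symmetric quivers.

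The relations \eqref{eq:R2} are chosen so that this filtration can be computed exactly (\S\ref{s:functions}). A depth estimate then shows that $\fa$ embeds in its loop algebra. It follows that the duals of the Weyl modules of $\fa$ are cyclic over the ring of symmetric polynomials (\S\ref{s:embedding}). Cyclotomic cocentres and the homology of quiver varieties are quotients of Weyl modules, and cyclicity forces the quotient maps to be bijective (\S\S\ref{s:klr} and \ref{s:coha}).

\subsection{Notations and conventions}
\begin{enumerate}
\item $S_\dd$ is the ring of polynomials in $\dd_i$ variables of colour $i$, for each $i\in I$, which are symmetric in each colour. The product of all the variables is $\pi_\dd$, and $\mathfrak m\subset S_\dd$ is the ideal of elements without constant term.
\item A subscript $\dd$ denotes the component of weight $\dd$. Duals are graded duals. A linear form \emph{lives in degree $N$} if it vanishes in all other degrees.
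\item We often use Newton's interpolation formula
\begin{equation}\label{eq:newton}
P(z)=\sum_{b=1}^aP\{x_1,\dots,x_b\}\prod_{s<b}(z-x_s)+P\{x_1,\dots,x_a,z\}\prod_{s\le a}(z-x_s).
\end{equation}
\end{enumerate}

\section{The current algebra and its Weyl modules}
We fix an arbitrary datum.

\subsection{The loop algebra}
Let $\ha$ be the Lie algebra with generators $e_{i,k}$, $k\in\Z$, and relations \eqref{eq:R1}, \eqref{eq:R2}, where $g$ is now any Laurent polynomial. Put $U=U(\fa)$ and $\hU=U(\ha)$.

The ring $S_\dd$ acts on the weight $\dd$ part of the free associative algebra on the $e_{i,k}$, by $s\cdot e_\ii[p]=e_\ii[sp]$. Here $x_r$ has colour $i_r$. The $r$-th power sum of the variables of colour $i$ acts as the derivation $e_{j,k}\mapsto\delta_{ij}e_{j,k+r}$. These derivations preserve the free Lie algebra and the relations. Hence $\fa_\dd$ and $U_\dd$ are finitely generated $S_\dd$-modules. Products and brackets are linear for the inclusions $S_{\dd'+\dd''}\subset S_{\dd'}\otimes S_{\dd''}$. Passing from polynomials to Laurent polynomials is a localisation, so
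\[
\ha_\dd=\fa_\dd[\pi_\dd^{-1}],\qquad\hU_\dd=U_\dd[\pi_\dd^{-1}].
\]

Call a nonzero weight \emph{small} if it is a multiple of some $\alpha_i$, or of the form $a\alpha_i+\alpha_j$.

\begin{lemma}\label{lem:small}
If $\dd$ is small, then $\fa_\dd\to\ha_\dd$ is injective.
\end{lemma}
\begin{proof}
We have $\fa_{\alpha_i}=\kk[x]$ and $\fa_{n\alpha_i}=0$ for $n\geq2$. Let $\dd=a\alpha_i+\alpha_j$ with $i\ne j$. If only \eqref{eq:R1} is imposed, then $p\mapsto\ad(e_i)^a(e_j)[p]$ identifies the weight $\dd$ component with the $\FS_a$-coinvariants of $\kk[x_1,\dots,x_a,y]$. Imposing \eqref{eq:R2} divides out the image of the ideal $J$ generated by the $P_{ij}\{x_1,\dots,x_b\}$, $b\le a$.

By \eqref{eq:newton}, $J$ is the smallest ideal modulo which $\prod_s(z-x_s)$ divides $P_{ij}(z,y)$. So $J$ is $\FS_a$-stable, and $\fa_\dd\cong B^{\FS_a}$ with $B=\kk[x_1,\dots,x_a,y]/J$. For $b\le m_{ij}+1$, the $b$-th generator of $J$ is monic in $x_b$ up to a scalar. Hence $B$ is free over $\kk[y]$, possibly of rank zero. In $B$, the product $x_1\cdots x_a$ divides $P_{ij}(0,y)$, which is a nonzero multiple of $y^{m_{ji}}$. Therefore $\pi_\dd$ acts injectively on $B$.
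\end{proof}

\subsection{Weyl modules}
For $\ww\in\N^I$, put $P_i(x)=x^{\ww_i}$. The \emph{Weyl module} $W^\ww$ is the quotient of $U$ by the right ideal generated by the elements
\begin{equation}\label{eq:R3}
e_i^a\bigl[g\cdot P_i\{x_1,\dots,x_a\}\bigr]\qquad(i\in I,\ 1\le a\le\ww_i+1,\ g\text{ a polynomial}).
\end{equation}
We put $V^\ww=W^\ww\otimes_U\hU$, and denote by $v$ the image of $1$ in either module. We have $ve_{i,k}=0$ for $k\geq\ww_i$. In particular $W^0=\kk$. Both $W_\dd^\ww$ and $V_\dd^\ww$ are $S_\dd$-modules.

\begin{lemma}\label{lem:smooth}
Every $u\in V^\ww$ is killed by $e_{i,k}$ for all $i$ and all large $k$.
\end{lemma}
\begin{proof}
This holds for $v$. Suppose that $u$ is killed by all $e_{i,k}$ with $k\geq N$, and consider $ue_{j,l}$. It suffices to show that $u[e_{i,k},e_{j,l}]=0$ for large $k$. This is clear if $i=j$ or $m_{ij}=0$. Otherwise, homogeneity shows that $x^{m_{ij}}$ is congruent to a multiple of $y$ modulo $P_{ij}$. So, for large $k$, the monomial $x^ky^l$ is congruent to an element of $(xy)^N\kk[x,y]$ modulo $P_{ij}\,\kk[x^{\pm1},y^{\pm1}]$. The case $a=1$ of \eqref{eq:R2} gives the claim.
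\end{proof}

\section{Correlation functions}\label{s:functions}

\subsection{From linear forms to rational functions}
Fix $\ww$ and $\dd$, and let $X$ be a set of $n$ variables, of which $\dd_i$ have colour $i$. Write $i(z)$ for the colour of $z\in X$, and put
\[
D=\prod_{z\in X}P_{i(z)}(z)\prod_{\substack{\{z,z'\}\subset X\\ i(z)\ne i(z')}}P_{i(z)i(z')}(z,z').
\]
The \emph{expansion} of a rational function for an ordering $z_1,\dots,z_n$ of $X$ is its image in the field $\kk((z_n))\cdots((z_1))$. Thus earlier variables are smaller. Put $e_i(z)=\sum_{k\in\Z}e_{i,k}z^{-k-1}$.

\begin{lemma}\label{lem:rational}
For $\phi\in(V^\ww_\dd)^*$ there is a unique $f\in S_\dd$ such that, for every ordering, the series
\[
G=\phi\bigl(v\,e_{i(z_1)}(z_1)\cdots e_{i(z_n)}(z_n)\bigr)
\]
is the expansion of $F=f/D$. The map $\phi\mapsto F$ is injective and $S_\dd$-linear. If $\phi$ lives in degree $N$, then $F$ has degree $-N-\deg\pi_\dd$.
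\end{lemma}
\begin{proof}
We may assume that $\phi$ is homogeneous. Currents of the same colour commute, and $P_{ij}(z,z')[e_i(z),e_j(z')]=0$ for $i\neq j$. So the series $f=DG$ is independent of the ordering, and symmetric in each colour. It contains no negative power of the first variable, hence no negative power of any variable. Being homogeneous, it is a polynomial. By Lemma \ref{lem:smooth}, $G$ lies in $\kk((z_n))\cdots((z_1))$, so it is the expansion of $f/D$. The other claims are immediate.
\end{proof}

We identify $(V_\dd^\ww)^*$ with its image $\CF^\ww_\dd\subset D^{-1}S_\dd$. This shows that the graded pieces of $V^\ww_\dd$ are finite-dimensional and vanish in large degrees.

\subsection{Wheel conditions}

\begin{lemma}\label{lem:wheel}
Let $F=f/D\in\CF^\ww_\dd$ and let $z_1,\dots,z_a\in X$ have colour $i$. Let $P(z)$ be either $P_i(z)$, or $P_{ij}(z,y)$ for some $y\in X$ of colour $j\ne i$. Then $P(z)^{a-1}$ divides $f|_{z_1=\dots=z_a=z}$.
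\end{lemma}
\begin{proof}
Let $\Phi$ be the series obtained by expanding $f/\prod_{s\le a}P(z_s)$ in descending powers of $z_1,\dots,z_a$. For $J\subset\{1,\dots,a\}$, let $\Res_J$ denote the coefficient of $\prod_{s\in J}z_s^{-1}$. We first show that
\begin{equation}\label{eq:res}
\Res_J\bigl(g\cdot P\{z_s:s\in J\}\cdot\Phi\bigr)=0
\end{equation}
for every nonempty $J$ and every polynomial $g$. We may assume that $|J|\le\deg_zP+1$, since otherwise the divided difference is zero.

Suppose that $P=P_{ij}(z,y)$. Use orderings that begin with $y$ and the $z_s$, $s\in J$. Form the alternating sum of the expansions of $F$ over the ways of placing each of these $z_s$ before or after $y$. By \eqref{eq:R2}, this sum is killed by $P\{z_s:s\in J\}$. Multiply this identity by $gD/\prod_{s\in J}P(z_s)$ and apply $\Res_J$. If some $z_s$ precedes $y$, then $1/P(z_s)$ expands as a power series in $z_s$, and the term contributes nothing. The one remaining term therefore vanishes. Dividing it by the $P(z_s)$, $s\notin J$, gives \eqref{eq:res}.

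If $P=P_i$, we use an ordering that begins with the $z_s$, $s\in J$, and clear the other denominators in the same way. Then \eqref{eq:res} follows from \eqref{eq:R3}.

Now write $\Phi=\sum_J\Phi_J$, where $\Phi_J$ collects the monomials in which the exponent of $z_s$ is negative exactly for $s\in J$. Fix $J$, and let $\Phi'$ be the part of $\Phi$ with nonnegative exponents in all $z_s$, $s\notin J$. It still satisfies \eqref{eq:res} for the nonempty subsets of $J$, and for $g$ a polynomial in the $z_s$, $s\in J$. Setting $z_s=z$ in $\Phi_J$, for all $s\in J$, gives
\[
\Res_J\Bigl(\Phi'\cdot\prod_{s\in J}(z-z_s)^{-1}\Bigr),
\]
where the product is expanded in powers of $z^{-1}$. Multiply this by $P(z)$, written by \eqref{eq:newton} with the nodes $z_s$, $s\in J$. The terms of the sum in \eqref{eq:newton} contribute zero by \eqref{eq:res}, and the last term contributes a polynomial in $z$. Summing over $J$, we find that $P(z)\,\Phi|_{z_1=\dots=z_a=z}$ is a polynomial.
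\end{proof}

\subsection{Elementary functions and their products}
Put
\[
\Omega^\ww_\dd=D^{-1}\prod_{\substack{\{z,z'\}\subset X\\ i(z)=i(z')}}(z-z')^2,\qquad\delta(\dd,\ww)=\sum_i\ww_i\dd_i(\alpha_i,\alpha_i)-(\dd,\dd).
\]
Then $\Omega_\dd^\ww$ has degree $-\delta(\dd,\ww)-\deg\pi_\dd$. For functions $F'$ and $F''$ of weights $\dd'$ and $\dd''$, with $\dd'+\dd''=\dd$, put
\[
(F'*F'')(X)=\sum F'(X')F''(X'').
\]
The sum runs over the decompositions $X=X'\sqcup X''$ into subsets of weights $\dd'$ and $\dd''$.

\begin{lemma}\label{lem:elementary}
We have $\Omega^\ww_\dd\in\CF^\ww_\dd$ and $\CF^\ww_{\dd'}*\CF^0_{\dd''}\subset\CF^\ww_\dd$. If $\dd''\ne0$, the elements of $\CF^\ww_{\dd'}*\CF^0_{\dd''}$ vanish on the image of $W^\ww_\dd$ in $V^\ww_\dd$.
\end{lemma}
\begin{proof}
The expansions of $\Omega=\Omega_\dd^\ww$ define a linear form on the free algebra on the $e_{i,k}$, $k\in\Z$. An expansion depends only on the relative order of those pairs of variables which occur together in a factor of the denominator. So the form kills the ideal generated by \eqref{eq:R1}.

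Let $P$ be as in Lemma \ref{lem:wheel}. The formula for divided differences gives
\[
P\{z_1,\dots,z_a\}\,\Omega=\sum_{s=1}^aF_s,
\]
where $F_s$ is a polynomial divided by $D/P(z_s)$.
\begin{itemize}
\item If $P=P_{ij}(z,y)$, the expansion of $F_s$ is unchanged when $z_s$ moves past $y$. It therefore cancels in the alternating sum given by a relation \eqref{eq:R2}, wherever this relation is inserted in a word.
\item If $P=P_i$ and $z_1,\dots,z_a$ come first, the expansion of $F_s$ has no negative power of $z_s$. So the form kills the right ideal generated by \eqref{eq:R3}.
\end{itemize}
Hence $\Omega\in\CF_\dd^\ww$.

There is a $\hU$-linear map $V^\ww\to V^\ww\otimes V^0$ with $v\mapsto v\otimes v$, because $\fa$ kills $v\in V^0$. Its transpose is the product $*$. It sends the image of $W^\ww$ into $V^\ww\otimes v$, which proves the last claim.
\end{proof}

\subsection{The filtration by clusters}
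Let $\lambda=(\lambda^i)_{i\in I}$, where $\lambda^i$ is a partition of $\dd_i$. Divide the variables of colour $i$ into \emph{clusters}, whose sizes are the parts of $\lambda^i$. Let $\varphi_\lambda$ be the specialisation which sets all the variables of each cluster $c$ equal to a new variable $y_c$. Let $S_\lambda$ be the ring of polynomials in the $y_c$ which are symmetric in the clusters of each given colour and size. Put
\[
\Omega_\lambda=\prod_cP_{i(c)}(y_c)^{-1}\prod_{\{c,c'\}}\omega(y_c,y_{c'})^{\min(|c|,|c'|)}.
\]
Here $\omega(y,y')$ is $(y-y')^2$ if the two colours agree, and $P_{ij}(y,y')^{-1}$ if they are $i\ne j$. Fix a total order on the $\lambda$ which refines the product of the dominance orders.

\begin{lemma}[cf.\ \cite{FS}]\label{lem:samecolour}
Let $f\in S_\dd$ satisfy $\varphi_\mu f=0$ for all $\mu>\lambda$. If $c\neq c'$ are clusters of $\lambda$ of the same colour, then $(y_c-y_{c'})^{2\min(|c|,|c'|)}$ divides $\varphi_\lambda f$.
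\end{lemma}
\begin{proof}
Let $b=|c'|\le|c|$ and $N=|c|+|c'|$. Specialise the other clusters, and write the remaining variables as $y+\xi_1,\dots,y+\xi_N$. Let $f_d$ be the component of degree $d$ in the $\xi_s$. It is symmetric, hence a polynomial in the power sums. So when $k$ of the $\xi_s$ equal $\xi$ and the others vanish, $f_d$ takes the value $p_d(k)\xi^d$, where $p_d$ is a polynomial in $k$ of degree at most $d$. By hypothesis, $p_d(k)=0$ for $0\le k<b$ and for $N-b<k\le N$. These are $2b$ distinct values. Thus $p_d=0$ for $d<2b$, and we take $k=b$.
\end{proof}

Let $\CF_{\le\lambda}\subset\CF^\ww_\dd$ be the submodule killed by all $\varphi_\mu$ with $\mu>\lambda$. Let $\CF_{<\lambda}$ be the kernel of $\varphi_\lambda$ on $\CF_{\le\lambda}$. These submodules form a finite filtration, which goes from $0$ to $\CF_\dd^\ww$.

\begin{proposition}\label{prop:filtration}
The map $\varphi_\lambda$ induces an isomorphism $\CF_{\le\lambda}/\CF_{<\lambda}\cong\Omega_\lambda S_\lambda$. Moreover,
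\begin{equation}\label{eq:generation}
\CF^\ww_\dd=S_\dd\,\Omega_\dd^\ww+\sum_{\dd''\ne0}\CF^\ww_{\dd-\dd''}*\CF^0_{\dd''}.
\end{equation}
\end{proposition}
\begin{proof}
Let $F=f/D\in\CF_{\le\lambda}$. By Lemma \ref{lem:wheel}, $P_{i(c)}(y_c)^{|c|-1}$ divides $\varphi_\lambda f$. Let $c,c'$ be clusters of colours $i\neq j$ and sizes $a\geq b$. Apply the lemma to $c$ and to each variable of $c'$, and then specialise $c'$. This shows that $P_{ij}(y_c,y_{c'})^{(a-1)b}$ divides $\varphi_\lambda f$.

Every irreducible factor of $P_{ij}$ involves both variables, since $P_{ij}$ is monic in each of them up to a scalar. So the divisors attached to different clusters or pairs of clusters, including those of Lemma \ref{lem:samecolour}, are coprime. Hence $\varphi_\lambda F\in\Omega_\lambda S_\lambda$.

For surjectivity, let $\cc_k\in\N^I$ count the clusters of $\lambda$ of size at least $k$ in each colour. For $g_k\in S_{\cc_k}$, Lemma \ref{lem:elementary} shows that $\CF_\dd^\ww$ contains
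\begin{equation}\label{eq:columns}
F=(g_1\Omega^\ww_{\cc_1})*(g_2\Omega^0_{\cc_2})*(g_3\Omega^0_{\cc_3})*\cdots.
\end{equation}
The term indexed by $X=X_1\sqcup X_2\sqcup\cdots$ is killed by $\varphi_\mu$, unless each $X_k$ meets each cluster of $\mu$ at most once. In that case, for every colour $i$ and every $r$,
\[
\sum_{k\le r}(\cc_k)_i\le\sum_s\min(\mu^i_s,r).
\]
This says that $\lambda^i$ dominates $\mu^i$. Hence $F\in\CF_{\le\lambda}$.

For $\mu=\lambda$ all these inequalities are equalities, which forces $X_k$ to meet exactly the clusters of size at least $k$. Therefore
\[
\varphi_\lambda F=\Bigl(\prod_c|c|!\Bigr)\,\Omega_\lambda\prod_kg_k(y_c:|c|\geq k).
\]
The products $\prod_kg_k$ span a subring of $S_\lambda$. It contains the power sums of the $y_c$ of each given colour and size, so it is all of $S_\lambda$. This proves the first claim. It also shows that the functions \eqref{eq:columns} span $\CF_\dd^\ww$, which gives \eqref{eq:generation}.
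\end{proof}

\section{The embedding in the loop algebra}\label{s:embedding}

\subsection{A depth estimate}

\begin{lemma}\label{lem:depth}
If $\dd\neq0$ is not small, then the $S_\dd$-module $\CF^0_\dd$ has depth at least $3$.
\end{lemma}
\begin{proof}
The ring $S_\lambda$ is a polynomial ring, and it is finite over $S_\dd$. Its depth is thus the number of clusters of $\lambda$. If $\dd$ involves at least three colours, the lemma follows from Proposition \ref{prop:filtration}.

Otherwise $\dd=a\alpha_i+b\alpha_j$ with $2\le a\le b$. Choose the total order so that the $\lambda$ with $\lambda^j=(b)$ are the largest. Let $\psi$ be the specialisation which sets all the variables of colour $j$ equal to $y$. Its kernel on $\CF_\dd^0$ is a step of the filtration. The subquotients of this kernel have $\lambda^j\ne(b)$, hence at least three clusters. So the kernel has depth at least $3$.

Let $z_1,\dots,z_a$ be the variables of colour $i$. By Lemma \ref{lem:wheel}, the image of $\psi$ lies in
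\[
M=\prod_{s=1}^aP_{ij}(z_s,y)^{-1}\cdot S_{a\alpha_i}[y].
\]
Let $\lambda^j=(b)$. Every cluster $c$ of colour $i$ has $|c|\le b$, so $P_{ij}(y_c,y)$ occurs in $\Omega_\lambda$ with exponent $-|c|$. By Lemma \ref{lem:samecolour}, an element of $M$ killed by all $\varphi_\mu$, $\mu>\lambda$, is therefore sent by $\varphi_\lambda$ into $\Omega_\lambda S_\lambda$. By Proposition \ref{prop:filtration}, every such value is attained on $\psi(\CF_{\le\lambda})$. Descending induction on $\lambda$ gives $\psi(\CF^0_\dd)=M$. This module has depth $a+1\geq3$, and the lemma follows.
\end{proof}

\subsection{Lie algebra homology}

\begin{theorem}\label{thm:embedding}
The map $\fa\to\ha$ is injective.
\end{theorem}
\begin{proof}
Let $\ba$ be the image of $\fa$, so that $V^0=\kk\otimes_{U(\ba)}\hU$. By the PBW theorem, $\hU$ is free over $U(\ba)$. So the Koszul complex $K=\Lambda^\bullet\ba\otimes\hU$ is a resolution of $V^0$. The augmentation of $\hU$ maps $K$ onto the Chevalley--Eilenberg complex $C=\Lambda^\bullet\ba$. In weight $\dd$, these are bounded complexes of graded $S_\dd$-modules, and the terms of $C_\dd$ are finitely generated.

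The terms of the kernel of $K_\dd\to C_\dd$ are direct sums of modules $(\Lambda^k\ba)_{\dd'}\otimes\hU_{\dd''}$ with $\dd''\ne0$. Such a module is a module over $S_{\dd'}\otimes S_{\dd''}$. The element $\pi_{\dd''}$ acts invertibly on it, and lies in the radical of the ideal generated by $\mathfrak m$. So its local cohomology $R\Gamma_{\mathfrak m}$ vanishes. The module $V^0_\dd$ is $\mathfrak m$-torsion, because its degrees are bounded above. Hence
\[
R\Gamma_{\mathfrak m}(C_\dd)\cong R\Gamma_{\mathfrak m}(K_\dd)\cong V^0_\dd.
\]

Let $n=\sum_i\dd_i$ be the dimension of $S_\dd$. Up to a shift of the internal grading, graded local duality turns this into $\CF_\dd^0\cong R\Hom_{S_\dd}(C_\dd,S_\dd)[n]$. Dualising again gives
\[
\HO_k(\ba)_\dd\cong\Ext^{n-k}_{S_\dd}(\CF^0_\dd,S_\dd).
\]
By the Auslander--Buchsbaum formula, the right side vanishes when $k$ is smaller than the depth of $\CF_\dd^0$. So Lemma \ref{lem:depth} gives $\HO_2(\ba)_\dd=0$ unless $\dd$ is small.

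Write $\ba=\mathfrak f/\mathfrak r$, where $\mathfrak f$ is the free Lie algebra on the $e_{i,k}$, $k\geq0$. We have $\mathfrak r\subset[\mathfrak f,\mathfrak f]$, so Hopf's formula gives $\HO_2(\ba)=\mathfrak r/[\mathfrak f,\mathfrak r]$. Thus the ideal $\mathfrak r$ is generated by its components of small weight. By Lemma \ref{lem:small}, these components already vanish in $\fa$. Therefore $\fa=\ba$.
\end{proof}

\subsection{Cyclicity}

\begin{theorem}\label{thm:cyclic}
The $S_\dd$-module $(W_\dd^\ww)^*$ is generated by one linear form, which lives in degree $\delta(\dd,\ww)$. Consequently, let $W^\ww_\dd\to M$ be a surjection of graded $S_\dd$-modules, where $M$ is nonzero in degree $\delta(\dd,\ww)$. Then it is an isomorphism.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:embedding} and the PBW theorem, $W^\ww\to V^\ww$ is injective. So the restriction $\CF^\ww_\dd\to(W^\ww_\dd)^*$ is surjective. By \eqref{eq:generation} and Lemma \ref{lem:elementary}, its image is generated by the restriction $\tau$ of $\Omega_\dd^\ww$. This form lives in degree $\delta(\dd,\ww)$.

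For the second claim, the submodule $M^*\subset S_\dd\tau$ contains a nonzero form living in the same degree as $\tau$. Such a form is a scalar multiple of $\tau$, so $M^*=(W_\dd^\ww)^*$.
\end{proof}

\subsection{Kac polynomials}

\begin{proof}[Proof of Theorem \ref{thm:kac}]
We first show that $\fa_\dd$ is supported on the line where all the variables are equal. It is spanned by the images of the maps
\[
\ell\colon p\mapsto[e_{i_1},[e_{i_2},\dots,e_{i_n}]\cdots][p].
\]
Expand the outer bracket by the Leibniz rule. The term containing $[e_{i_1},e_{i_r}]$ vanishes when $p$ is divisible by a fixed power of $x_1-x_r$. So $\ell$ vanishes on the multiples of a power of $\prod_{r\geq2}(x_1-x_r)$. By induction on $n$, it also vanishes on a power of the ideal $(x_r-x_s:r,s\geq2)$. The common zero locus of these two ideals is the required line.

Let $t\in S_\dd$ be the mean of the variables. It follows that $\fa_\dd$ is finitely generated over $\Q[t]$, and that $\pi_\dd-t^n$ acts nilpotently on it. Hence $\ha_\dd=\fa_\dd[t^{-1}]$. By Theorem \ref{thm:embedding}, $\fa_\dd$ is a free $\Q[t]$-module. Record the degree $2k$ by $q^k$, and let $B_\dd(q)$ be the graded rank of this module. Then $\ha_\dd/\fa_\dd$ has character $B_\dd(q)(q^{-1}+q^{-2}+\cdots)$.

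We compute the character of $V^0$ in two ways, by the PBW theorem and by Proposition \ref{prop:filtration}. Put $\langle\lambda^i,\lambda^j\rangle=\sum_{r,s}\min(\lambda^i_r,\lambda^j_s)$, and let $n_k(\lambda^i)$ be the number of parts of $\lambda^i$ equal to $k$. As series in $q^{-1}$, we obtain
\[
\Exp\Bigl(\frac1{q-1}\sum_\dd B_\dd(q)z^\dd\Bigr)=\sum_\lambda\frac{\prod_{i,j}q^{q_{ij}\langle\lambda^i,\lambda^j\rangle}}{\prod_iq^{\langle\lambda^i,\lambda^i\rangle}\prod_{i,k}\prod_{r=1}^{n_k(\lambda^i)}(1-q^{-r})}\,z^{|\lambda|}.
\]
Here $\Exp$ is the plethystic exponential. Hua's formula \cite{Hua} is this same identity with $A_\dd$ in place of $B_\dd$. Therefore $B_\dd=A_\dd$.
\end{proof}

\section{Cocentres and centres of quiver Hecke algebras}\label{s:klr}

\subsection{Quiver Hecke algebras}
We recall the following from \cite{KL,Rou}. The algebra $R_\dd$ is generated by polynomials in $x_1,\dots,x_n$, by crossings $\psi_1,\dots,\psi_{n-1}$, and by idempotents $1_\ii$ indexed by the words of weight $\dd$. It acts faithfully on $\bigoplus_\ii\kk[x_1,\dots,x_n]1_\ii$.
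\begin{itemize}
\item A crossing of two strands of the same colour acts by a divided difference.
\item A crossing of colours $i\ne j$ exchanges the two strands. In one of the two directions, which we may choose, it also multiplies by $P_{ij}$.
\end{itemize}
Choose a reduced word for each $w\in\FS_n$, and let $\psi_w$ be the corresponding product of crossings. The elements $p\,\psi_w1_\ii$, with $p$ a monomial, form a basis of $R_\dd$. The centre of $R_\dd$ is $S_\dd$.

The quotient $R_\dd^\ww$ is defined by the relations $P_{i_1}(x_1)1_\ii=0$. We use one deeper fact.

\begin{theorem}[{\cite[Proposition 3.10]{SVV}}]\label{thm:symmetric}
The algebra $R^\ww_\dd$ is finite-dimensional and symmetric. It has a symmetrising form which lives in degree $\delta(\dd,\ww)$.
\end{theorem}

The nil-Hecke algebra $R_{n\alpha_i}$ is the algebra of $S_{n\alpha_i}$-linear endomorphisms of $\kk[x_1,\dots,x_n]$. The matrix trace identifies its cocentre with $S_{n\alpha_i}$, and sends the class of a polynomial $p$ to $\sum_{w}w(p)$. In characteristic zero, this cocentre is therefore spanned by polynomials.

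\subsection{Generators of the cocentre}

\begin{lemma}[cf.\ \cite{HS}]\label{lem:span}
The classes $[p\,1_\ii]$, with $p$ a polynomial, span $\Tr(R_\dd)$.
\end{lemma}
\begin{proof}
We treat $p\,\psi_w1_\ii$ by induction on the length $l$ of $w$. Work modulo commutators and basis elements of smaller length. Then polynomials move through crossings by permuting the variables, $\psi_w$ is independent of the reduced word, and nonreduced products of $l$ crossings vanish. If $w\ii\ne\ii$, our element is a commutator. So assume that $w\ii=\ii$.

Let $s$ be a simple reflection such that $sws\ne w$ has length at most $l$. Then $w$ has a reduced word which begins or ends with $s$. Move that crossing to the other end. Our element becomes either zero or an element $p'\psi_{sws}1_{s\ii}$ of length $l$.

By \cite[Theorem 3.2.9]{GP}, a sequence of such conjugations brings $w$ to an element of minimal length in its conjugacy class. The cycles of such an element are intervals, and $\ii$ is constant on each of them. So our element now lies in a tensor product of nil-Hecke algebras, where the claim is known.
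\end{proof}

\subsection{Relations in the cocentre}

\begin{proposition}\label{prop:trace}
The assignment $e_\ii[p]\mapsto[p\,1_\ii]$ defines a surjective algebra morphism $U\to\bigoplus_\dd\Tr(R_\dd)$. It induces surjections of graded $S_\dd$-modules $W^\ww_\dd\to\Tr(R_\dd^\ww)$.
\end{proposition}
\begin{proof}
Surjectivity is Lemma \ref{lem:span}, and \eqref{eq:R1} follows from the description of $\Tr(R_{2\alpha_i})$.

To check \eqref{eq:R2}, we use the maps of Rouquier's Serre complex \cite{Rou}, for an arbitrary number $a$ of strands of colour $i$. Let $\dd=a\alpha_i+\alpha_j$, $P=P_{ij}(\,\cdot\,,y)$ and $\ii_p=i^pji^{a-p}$. Put
\[
M_p=\kk[x_1,\dots,x_a,y]^{\FS_p\times\FS_{a-p}}\,1_{\ii_p}.
\]
The averaging projection onto $M_p$ is an idempotent $\epsilon_p\in R_\dd$. It has rank one in a product of nil-Hecke algebras, which is a matrix algebra of size $p!\,(a-p)!$. So, for $s\in S_\dd$,
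\begin{equation}\label{eq:rank}
[s1_{\ii_p}]=p!\,(a-p)!\,[s\epsilon_p].
\end{equation}

Write an element of $M_p$ as $\phi(L,L')$, where $L$ and $L'$ are the sets of variables to the left and to the right of the strand $j$. Define $d\colon M_p\to M_{p-1}$ and $d'\colon M_{p-1}\to M_p$ by
\[
(d\phi)(L,L')=\sum_{x'\in L'}\frac{\phi(L\cup x',L'\setminus x')}{\prod_{u\in L'\setminus x'}(x'-u)},\qquad(d'\phi)(L,L')=\sum_{x\in L}\frac{P(x)\,\phi(L\setminus x,L'\cup x)}{\prod_{u\in L\setminus x}(x-u)}.
\]
Each map is a crossing with the strand $j$ followed by divided differences. So they are given by elements of $\epsilon_{p-1}R_\dd\epsilon_p$ and $\epsilon_pR_\dd\epsilon_{p-1}$. We set $d=0$ on $M_0$ and $d'=0$ on $M_a$.

Consider $(dd'+d'd)\phi$. The term in which $x\in L$ and $x'\in L'$ are exchanged occurs twice, with the factors $(x-x')^{-1}$ and $(x'-x)^{-1}$. These two occurrences cancel. The remaining terms give
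\[
dd'+d'd=P\{x_1,\dots,x_a\}\quad\text{on }M_p.
\]
Multiply by $g\in S_\dd$ and take the alternating sum over $p$ in the cocentre. The left side telescopes to zero, since $[gd'd\epsilon_p]=[gdd'\epsilon_{p-1}]$. With \eqref{eq:rank}, we get
\[
\sum_{p=0}^a(-1)^p\binom ap\bigl[g\,P\{x_1,\dots,x_a\}1_{\ii_p}\bigr]=0.
\]
This is \eqref{eq:R2} for symmetric $g$. By \eqref{eq:R1}, the general case follows by averaging $g$.

Finally, let $\ii$ begin with $i^a$. The polynomials $p$ with $p1_\ii=0$ in $R^\ww_\dd$ form an ideal. This ideal contains $P_i(x_1)$, and it is stable under the divided differences in $x_1,\dots,x_a$. So it contains $P_i\{x_1,\dots,x_a\}$, which gives \eqref{eq:R3}.
\end{proof}

\subsection{The centre conjecture}

\begin{proof}[Proof of Theorem \ref{theorem:dummy}\ (1) and (2)]\renewcommand{\qedsymbol}{}
\end{proof}
\vspace{-2em}
Suppose that $R^\ww_\dd\ne0$. By Theorem \ref{thm:symmetric}, its cocentre is nonzero in degree $\delta(\dd,\ww)$. Proposition \ref{prop:trace} and Theorem \ref{thm:cyclic} then give
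\begin{equation}\label{eq:weyltrace}
W^\ww_\dd\cong\Tr(R^\ww_\dd).
\end{equation}
They also show that the symmetrising form $\tau$ generates $\Tr(R_\dd^\ww)^*$ over $S_\dd$. The map $z\mapsto\tau(z\,\cdot\,)$ is an $S_\dd$-linear isomorphism $Z(R^\ww_\dd)\to\Tr(R_\dd^\ww)^*$. Hence $Z(R^\ww_\dd)=S_\dd\cdot1$. This proves Theorem \ref{thm:centre}(2), which is trivial when $R_\dd^\ww=0$.

Now fix $\dd$ and a degree $N$, and take all the $\ww_i$ large. Then $U_\dd\to W^\ww_\dd$ is bijective in degree $N$. Also $R^\ww_\dd\ne0$, because the grading of $R_\dd$ is bounded below. By \eqref{eq:weyltrace}, the map $U_\dd\to\Tr(R_\dd)$ is injective in degree $N$. This proves Theorem \ref{thm:centre}(1).\qed

\section{The CoHA realisation}\label{s:coha}
Let $Q$ be a quiver without loops, with its datum. The stack $\FN_\dd$ is then the strictly seminilpotent stack of \cite{Hen,SV}. We place $\HO^\BM_{2\dim\FN_\dd-N}(\FN_\dd)$ in degree $N$, and $S_\dd$ acts by tautological classes. In a product, the left factor corresponds to the submodule.

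\subsection{The shuffle formula}
We use two results of Schiffmann and Vasserot \cite[Theorem A and \S4]{SV}.
\begin{enumerate}
\item[(a)] The homology $\CH_\dd$ is pure and even. The $\mathbf k$-module $\CH^T_\dd$ is free, and $\CH^T\otimes_{\mathbf k}\Q=\CH$.
\item[(b)] The module $\CH^T_\dd$ is torsion-free over $\mathbf k\otimes S_\dd$.
\end{enumerate}
By (b) and the localisation theorem, the pushforward to the stack of representations of the double quiver is an injection $\CH^T_\dd\to\mathbf k\otimes S_\dd$. It is a morphism to the shuffle algebra (cf.\ \cite{YZ}). With our twist, it is given by
\begin{equation}\label{eq:shuffle}
e_\ii[p]\longmapsto\sum_\sigma\sigma\Bigl(p\prod_{r<s}\zeta_{i_ri_s}(x_r,x_s)\Bigr),\qquad\zeta_{ii}(x,x')\coloneqq\frac{x-x'+\hbar}{x-x'},
\end{equation}
where $\sigma$ runs over the colour-preserving permutations. For $i\ne j$, the relations $t_h+t_{h^*}=\hbar$ give $\zeta_{ji}(y,x)=\zeta_{ij}(x+\hbar,y)$.

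The image of $e_i^c[1]$ is a polynomial of degree zero, so it equals its value at $\hbar=0$. Hence, for symmetric $g$,
\begin{equation}\label{eq:onevertex}
e_i^c[g]\longmapsto c!\,g.
\end{equation}

\begin{lemma}\label{lem:relations}
The relations \eqref{eq:Y1} and \eqref{eq:Y2} hold in $\CH^T$.
\end{lemma}
\begin{proof}
We apply \eqref{eq:shuffle}. For \eqref{eq:Y1}, the function $(x_1-x_2-\hbar)\zeta_{ii}(x_1,x_2)$ is antisymmetric, so its symmetrisation vanishes.

For \eqref{eq:Y2}, put $P(x)=\zeta_{ij}(x,y)$, and let $\Delta$ be the Vandermonde determinant. For $L\subset\{1,\dots,a\}$, let $x^L$ be obtained from $(x_1,\dots,x_a)$ by adding $\hbar$ to the entries indexed by $L$. Then
\[
\prod_{r\in L,\ s\notin L}\zeta_{ii}(x_r,x_s)=\Delta(x^L)/\Delta(x).
\]
Using \eqref{eq:onevertex} on each side of $e_j$, we see that the left side of \eqref{eq:Y2} maps to
\[
\frac{a!\,g}{\Delta(x)}\sum_L(-1)^{|L|}\prod_{s\in L}P(x_s)\prod_{s\notin L}P(x_s+\hbar)\cdot\Delta(x^L)P\{x^L\}.
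\]
Now $\Delta(x)P\{x\}$ is the determinant with rows $\mathbf r(x_s)$, where $\mathbf r(\xi)=(1,\xi,\dots,\xi^{a-2},P(\xi))$. So the sum over $L$ is the determinant with rows
\[
P(x_s+\hbar)\,\mathbf r(x_s)-P(x_s)\,\mathbf r(x_s+\hbar).
\]
The last column of this matrix is zero.
\end{proof}

\subsection{Generation}
The group $\HO^\BM_k$ of a quotient stack $Y$ has Hodge weights at least $-k$. Let $\mathrm A(Y)$ be the sum over $k$ of the parts of weight $-k$. For a closed substack $Y'$, the sequence
\begin{equation}\label{eq:lowest}
\mathrm A(Y')\to\mathrm A(Y)\to\mathrm A(Y\setminus Y')\to0
\end{equation}
is exact. By (a), $\mathrm A(\FN_\dd)=\CH_\dd$. The next lemma is from \cite[\S5]{SV}. We recall the argument, because we need the statement without localisation.

\begin{lemma}\label{lem:generation}
The $e_{i,k}$ generate $\CH$ over $\Q$, and $\CH^T$ over $\mathbf k$.
\end{lemma}
\begin{proof}
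By graded Nakayama it suffices to treat $\CH$. We argue by induction on $\dd$. The case $\dd=c\alpha_i$ follows from \eqref{eq:onevertex}, since $\FN_{c\alpha_i}=\mathrm{BGL}_c$.

Let $\FN_{\dd,i,c}$ be the stack of modules whose socle has dimension $c$ at the vertex $i$. Restrict the extension correspondence for $(c\alpha_i,\dd-c\alpha_i)$ to this stratum. It maps isomorphically onto $\FN_{\dd,i,c}$. It is also a vector bundle stack over $\mathrm{BGL}_c\times\FN_{\dd-c\alpha_i,i,0}$. Indeed, if $E_i$ is the simple module at $i$, the obstruction space $\Ext^2(M,E_i)=\Hom(E_i,M)^*$ vanishes there.

Together with \eqref{eq:lowest}, this shows that $\CH_{c\alpha_i}\CH_{\dd-c\alpha_i}$ maps onto $\mathrm A(\FN_{\dd,i,c})$. By descending induction on $c$, the subalgebra generated by the $e_{i,k}$ contains the image of $\mathrm A\bigl(\bigcup_{c\geq1}\FN_{\dd,i,c}\bigr)$. For $\dd\ne0$, these closed substacks cover $\FN_\dd$ as $i$ varies. We conclude by \eqref{eq:lowest}.
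\end{proof}

At $\hbar=t_h=0$, the relations \eqref{eq:Y1} and \eqref{eq:Y2} are equivalent to \eqref{eq:R1} and \eqref{eq:R2}. We thus have a surjective algebra morphism $\theta\colon U\to\CH$, which is $S_\dd$-linear in weight $\dd$.

\subsection{Nakajima quiver varieties}
We recall the following from \cite{Nak94,Nak98}. The variety $\CM(\dd,\ww)$ is smooth of dimension $\delta(\dd,\ww)$. It is homotopy equivalent to its projective Lagrangian core $\CL=\CL(\dd,\ww)$. The homology of $\CL$ is therefore pure. We grade it so that $\HO_0(\CL)$ has degree $\delta(\dd,\ww)$.

The core is nonempty exactly when $\ww-\dd$ is a weight of the simple module of highest weight $\ww$. By \cite{KK}, this happens exactly when $R_\dd^\ww\ne0$.

\begin{proposition}\label{prop:nakajima}
If $\CL\ne\emptyset$, there is an isomorphism of graded $S_\dd$-modules $W_\dd^\ww\cong\HO_*(\CL,\Q)$. The resulting map $U_\dd\to\HO_*(\CL,\Q)$ factors through $\theta$.
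\end{proposition}
\begin{proof}
Following \cite{CB}, add to $Q$ a vertex $\infty$, joined to each $i$ by $\ww_i$ arrows. Use primes for the objects attached to this new quiver, and put $\dd'=\dd+\alpha_\infty$. The modules whose socle is concentrated at $\infty$ form an open substack $\CL\times\mathrm B\mathbb G_{\mathrm m}$ of $\FN'_{\dd'}$. Let $y$ be the tautological class at $\infty$. Restricting to this substack and setting $y=0$ gives an $S_\dd$-linear map
\[
\rho\colon\CH'_{\dd'}\to\HO_*(\CL).
\]
It is surjective, by \eqref{eq:lowest} and the purity of $\HO_*(\CL)$. It kills every product whose first factor is $e_{i,k}$ with $i\in I$, because such a product is supported outside the open substack.

By Lemma \ref{lem:generation} for the new quiver, the map
\[
U_\dd\to\HO_*(\CL),\qquad u\mapsto\rho\bigl(e_{\infty,0}\,\theta(u)\bigr),
\]
is therefore surjective. Consider the relation \eqref{eq:R2} for the pair $(i,\infty)$, multiplied on the right by an element of $\CH$. The map $\rho$ kills all its terms except the one beginning with $e_\infty$. Since $P'_{i\infty}(x,0)=\pm P_i(x)$, our map kills the right ideal generated by \eqref{eq:R3}. So it induces a surjection $W^\ww_\dd\to\HO_*(\CL)$. As $\HO_0(\CL)\ne0$, Theorem \ref{thm:cyclic} shows that this is an isomorphism.
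\end{proof}

\subsection{The presentation and the cohomology ring}

\begin{proof}[Proof of Theorem \ref{thm:coha}]
Let $u\in U_\dd$ satisfy $\theta(u)=0$. When all the $\ww_i$ are large, $\CL(\dd,\ww)$ is nonempty, and Proposition \ref{prop:nakajima} shows that $u$ vanishes in $W^\ww_\dd$. Hence $u=0$. So $\theta\colon U\to\CH$ is an isomorphism.

Let $\mathbf Y$ be the $\mathbf k$-algebra presented by \eqref{eq:Y1} and \eqref{eq:Y2}. Lemmas \ref{lem:relations} and \ref{lem:generation} give a surjection $\mathbf Y\to\CH^T$. It splits as a map of $\mathbf k$-modules, since $\CH^T$ is free. After applying $-\otimes_{\mathbf k}\Q$ it becomes the isomorphism $\theta$. By graded Nakayama, its kernel is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:centre}(3)]
If $\CL$ is empty, both rings are zero. Otherwise, \eqref{eq:weyltrace} and Proposition \ref{prop:nakajima} give isomorphisms of $S_\dd$-modules
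\[
Z(R_\dd^\ww)\cong(W^\ww_\dd)^*\cong\HO^*(\CL)\cong\HO^*(\CM(\dd,\ww)).
\]
The unit of each of the two rings corresponds to a nonzero form living in degree $\delta(\dd,\ww)$. By Theorem \ref{thm:cyclic}, each unit generates the module. So both rings are the quotient of $S_\dd$ by the annihilator of $W^\ww_\dd$.
\end{proof}

\section{Loops and positive characteristic}
The top-degree theorem of \cite{Hen} holds over $\Z$ and allows loops. Our results cover neither case. When there are loops, the strictly seminilpotent CoHA needs generators in every weight $n\alpha_i$, and we do not know the replacement for \eqref{eq:R2}. Characteristic zero is used throughout, notably in Lemma \ref{lem:samecolour}, Proposition \ref{prop:filtration} and Lemma \ref{lem:span}. An integral version would need divided powers of the currents. We make no claim about the centre conjecture in positive characteristic.

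\end{document}
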